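# Thin groups with Kazhdan's property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Zariski dense subgroup of infinite index in a higher rank arithmetic group which has Kazhdan's property (T). It is virtually a quotient of a group generated by two Kazhdan groups, subject only to commutation relations between finite subgroups. Property (T) follows from an angle estimate. Thinness follows from a family of block matrix representations with a free parameter, which we prove to be faithful by a positivity argument.

**Contents.** 1. Introduction. 2. A criterion for property (T). 3. Sparse expanding families of finite subgroups. 4. Configurations of subspaces and positive maps. 5. Faithful representations by block matrices. 6. Thin quotients.

## 1. Introduction

A subgroup of $\mathrm{GL}_n(\mathbf Z)$ is called **thin** if it has infinite index in the group of integer points of its Zariski closure, see [Sar] and [KLLR]. Thin groups share many features with lattices, including strong approximation and expansion of their congruence quotients. The following well-known problem asks whether they can also share the main rigidity property of higher rank lattices.

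**Question 1.1.** Does there exist a thin group with Kazhdan's property (T)? Does some semisimple Lie group contain a discrete, Zariski dense Kazhdan subgroup of infinite covolume?

To our knowledge, all Kazhdan subgroups of $\mathrm{GL}_n(\mathbf Z)$ found so far are arithmetic. The groups $\mathrm{EL}_n(\mathbf Z[x])$ have (T) for $n\ge3$ (Shalom and Vaserstein; see also [EJ]) and embed in $\mathrm{SL}_n(\mathbf R)$, but not discretely. The rigid non-arithmetic groups of Bass–Lubotzky [BL] are fibre products, and they project onto a lattice in each factor. Combination theorems, such as those of Danciger–Guéritaud–Kassel [DGK], produce thin groups containing higher rank lattices, but those groups act on trees without a fixed point, and so fail (T). In the other direction, Venkataramana [Ve] showed that a Zariski dense subgroup of $\mathrm{SL}_n(\mathbf Z)$ containing the standard copy of $\mathrm{SL}_3(\mathbf Z)$ has finite index.

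We answer both parts of Question 1.1 positively.

**Theorem 1.2.** *There exist a $\mathbf Q$-simple algebraic group $\mathbf S$ of $\mathbf Q$-rank at least $2$, and a Zariski dense subgroup of infinite index in $\mathbf S(\mathbf Z)$ which has Kazhdan's property (T).*

We shall deduce this from the following.

**Theorem 1.3.** *There exist an arithmetic Kazhdan group $\mathscr P$, a copy $\mathscr P'$ of it, and finite subgroups $P_t\le\mathscr P$ and $P'_t\le \mathscr P'$, indexed by a finite set $\mathcal I$, such that the group*
$$G=(\mathscr P*\mathscr P')\,/\,\langle\!\langle\,[P_t,P'_t]\mid t\in\mathcal I\,\rangle\!\rangle$$
*has the following properties.*

1. *$G$ has Kazhdan's property (T).*
2. *There is a homomorphism $\rho\colon G\to \mathrm{GL}_N(\mathbf Z[T])$ whose specialization $\rho_T$ is faithful for every sufficiently large integer $T$.*
3. *For some $\gamma\in G$, the spectral radius of $\rho_T(\gamma)$ tends to infinity with $T$.*

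The starting point is the work of Caprace–Conder–Kaluba–Witzel [CCKW] on generalized triangle groups. They obtain (T) from the angles between finite subgroups. They then observe that the defining relations of their Kac–Moody–Steinberg groups are satisfied by block triangular matrices whose off-diagonal blocks are free parameters. Those representations are in positive characteristic, and they serve to produce finite quotients. We keep both steps, but we replace two of the finite vertex groups by arithmetic groups, which allows the second step to take place over $\mathbf Z$.

The two steps pull in opposite directions. Property (T) requires many relations, while each relation imposes linear conditions on the off-diagonal blocks. We reconcile them with $O(n)$ finite subgroups, acting in dimension $n$ and each moving a subspace of bounded dimension. Enough freedom then remains to make the off-diagonal blocks preserve the cone of positive semidefinite matrices. Proving faithfulness by means of an invariant cone is an idea going back to Tits and Vinberg; compare [DGK].

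The construction gives a very large $N$, and it does not identify $\mathbf S$. It also leaves the following open.

**Question 1.4.** Does $\mathrm{Sp}(n,1)$ contain a discrete, Zariski dense Kazhdan subgroup of infinite covolume?

Section 2 contains the criterion for property (T). The groups $\mathscr P$ and $P_t$ are constructed in Section 3, and the off-diagonal blocks in Section 4. Theorem 1.3 is proved in Section 5, and Theorem 1.2 in Section 6.

## 2. A criterion for property (T)

Given a unitary representation of a group and a subgroup $Q$, we write $p_Q$ for the orthogonal projection onto the $Q$-fixed vectors. A finite family $(P_t)_{t\in\mathcal I}$ of finite subgroups of a group $K$ is called **$\lambda$-expanding** if
$$\frac1{|\mathcal I|}\sum_{t}p_{P_t}\le p_K+\lambda$$
in every unitary representation of $K$. If $\lambda<1$, then the $P_t$ generate $K$ (consider $\ell^2(K/\langle P_t\mid t\in\mathcal I\rangle)$), and $K$ has (T).

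The following is a variant of the angle criteria of Dymara–Januszkiewicz [DJ], Ershov–Jaikin-Zapirain [EJ] and Kassabov [K2].

**Proposition 2.1.** *Let $G$ be generated by subgroups $K$ and $K'$. Let $(P_t)_{t\in\mathcal I}$ and $(P'_t)_{t\in\mathcal I}$ be $\lambda$-expanding families in $K$ and $K'$ respectively, with $\lambda<1/2$. If $P_t$ commutes with $P'_t$ for all $t$, then $G$ has (T).*

*Proof.* By the Delorme–Guichardet theorem [BHV], it suffices to find a fixed point for any affine isometric action of $G$ on a Hilbert space. Let $\pi$ be the linear part of the action. Choose points $x$ and $y$ fixed by $K$ and $K'$ respectively, and put $v=y-x$.

For $a\in P_t$, the point $a\cdot y=y+(\pi(a)-1)v$ is fixed by $P'_t$. Hence $(1-p_{P'_t})(1-p_{P_t})v=0$. The two projections commute, so $\|v\|^2\le\|p_{P_t}v\|^2+\|p_{P'_t}v\|^2$. Averaging over $t$ gives
$$(1-2\lambda)\|v\|^2\le\|p_Kv\|^2+\|p_{K'}v\|^2 .$$
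Replacing either $x$ by $x+p_Kv$, or $y$ by $y-p_{K'}v$, we thus multiply $\|v\|^2$ by at most $\frac12+\lambda$, while moving by at most $\|v\|$. The iteration converges to a point fixed by $G$. ∎

To verify expansion we use the following notation. For an operator $0\le A\le1$ on the space of a unitary representation, and a subgroup $Q$, put
$$d_A(Q)=\sup_{g\in Q}\|(g-1)A\|.$$

**Lemma 2.2.**

1. *We have $\|(1-p_Q)A\|\le d_A(Q)\le 2\|(1-p_Q)A\|$.*
2. *If $A\le p_Q+\delta$, then $d_A(Q)\le2\sqrt\delta$.*
3. *If each element of $Q$ is a product of $k$ elements of $\bigcup_i Q_i$, then $d_A(Q)\le k\max_i d_A(Q_i)$.*

*Proof.* The vector $p_Q\xi$ lies in the closed convex hull of $Q\xi$, and $(g-1)p_Q=0$ for $g\in Q$. This gives (1). For (2), note that $\|(1-p_Q)A\|^2\le\|(1-p_Q)A(1-p_Q)\|\le\delta$. Assertion (3) is the triangle inequality. ∎

## 3. Sparse expanding families of finite subgroups

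### 3.1. The groups $\mathscr P(F)$

For $d\ge3$, let $M=M^+\oplus M^-$ be the even unimodular lattice whose summands are totally isotropic, with dual bases $e_1,\dots,e_d$ and $e_1^*,\dots,e_d^*$. A **root** is a vector $r$ with $\langle r,r\rangle=2$. For an isotropic vector $a$ and a vector $b\perp a$ in an even lattice, the Eichler transformation
$$E(a,b)\colon x\mapsto x+\langle x,b\rangle a-\langle x,a\rangle b-\tfrac12\langle b,b\rangle\langle x,a\rangle a$$
is an isometry, and it depends additively on $b$.

Let $\Omega\le \mathrm O(M)$ be the elementary group of type $D_d$, and let $H$ be the group generated by the reflections in the roots of $M$. We use the following known facts.

- $\Omega$ and $H$ have (T), see [BHV].
- $\Omega$ has index $2$ in $H$. This follows from Eichler's transitivity criterion, see [GHS, §3].
- Every element of $\Omega$ is a product of $O(d^2)$ elements of the standard root subgroups, with an absolute implied constant. This follows from Carter–Keller's theorem for $\mathrm{SL}_3(\mathbf Z)$ and Tavgen's rank reduction, see [Ta] and [VSS].

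Let $F$ be a free abelian group of finite rank. Put $L=M\oplus(F\oplus F^*)$, where $F\oplus F^*$ is hyperbolic and orthogonal to $M$. The maps $E(f,m)$, with $f\in F$ and $m\in M$, generate a nilpotent group $U(F)$. It is a central extension of $\mathrm{Hom}(M,F)$ by $\Lambda^2F=\langle E(f,f')\mid f,f'\in F\rangle$. We set
$$\mathscr P(F)=H\ltimes U(F)\le \mathrm O(L).$$
For $y\in\mathrm{Hom}(M,F)$, let $g_y\in U(F)$ be an element with $g_ym=m+y(m)$ for all $m\in M$. It is unique modulo $\Lambda^2F$, which is central in $\mathscr P(F)$. A split injection $F_0\to F$ induces an embedding $\mathscr P(F_0)\to\mathscr P(F)$.

The next lemma rests on the angle between two abelian subgroups generating a Heisenberg group, as in [EJ, §4] and [CCKW]. What matters is that the bound does not depend on $F$.

**Lemma 3.1.** *There is an absolute constant $C_0$ such that the following holds in every unitary representation of $\mathscr P(F)$. If $A$ is an average of projections $p_Q$, where each $Q$ contains a conjugate of a reflection of $H$, then*
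$$A\le p_{\mathscr P(F)}+C_0\,d\,\max\{d_A(\Omega),\,d_A(E(e_1,F))\}.$$
*The same holds for weak limits of such averages.*

*Proof.* Let $\eta$ be the maximum in the statement. Each basis vector $a$ of $M$ lies in $\pm\Omega e_1$, so $d_A(E(a,F))\le3\eta$.

Put $X=E(e_1,F)$ and $Y=E(e_1^*,F)$. The commutators $[x,y]$ with $x\in X$ and $y\in Y$ generate $\Lambda^2F$. Disintegrate the representation over the characters of $\Lambda^2F$. For a character $\chi\ne1$ there are $x$ and $y$ with $|\chi([x,y])-1|\ge\sqrt3$, since we may replace $x$ by a power. In the corresponding fibre, every vector therefore satisfies
$$\|\xi\|\le4\|\xi-p_X\xi\|+4\|\xi-p_Y\xi\|.$$
It follows that $d_A(\Lambda^2F)=O(\eta)$.

The group $K=\Omega\ltimes U(F)$ is the product of $\Omega$, of the $2d$ groups $E(a,F)$, and of $\Lambda^2F$. Hence $d_A(K)=O(d\eta)$. Finally, $K$ has index $2$ in $\mathscr P(F)$, so that $p_K$ commutes with $A$, and $Ap_K=p_{\mathscr P(F)}$. ∎

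A **frame** is a tuple of pairwise orthogonal roots. To a frame with $j$ roots we attach its real span $W$, which is positive definite, and the group $P\cong(\mathbf Z/2)^j$ generated by its reflections. A family of frames is called $\lambda$-expanding if the associated groups are.

### 3.2. Expanding families of frames in $M$

**Lemma 3.2.** *Let $\varepsilon>0$. For all large $j$ and $d=3j$, there is a finite family of frames in $M$ (repetitions allowed) which is $\varepsilon$-expanding in $H$. Each of these frames has $j$ roots and spans a primitive sublattice.*

*Proof.* Let $H_0$ be the group $H$ for $d=3$, and fix a finite set $\Sigma$ of reflections generating it. By (T), there is $\kappa\in(0,1)$ such that
$$\frac1{|\Sigma|}\sum_{s\in\Sigma}p_{\langle s\rangle}\le1-\kappa(1-p_{H_0}).$$

Split $M$ into $j$ orthogonal coordinate blocks of rank $6$. Choosing a root of $\Sigma$ in each block and applying $g\in\mathrm{SL}(M^+)$ gives a frame. Let $A_g$ be the average of $p_P$ over the $|\Sigma|^j$ choices. The blocks commute, so
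$$A_g\le\prod_{i=1}^j\big(1-\kappa(1-p_{\langle u_i\rangle})\big),\qquad u_i=E(ge_{3i-1},ge_{3i})\in\Lambda^2M^+ .$$

Let $\chi\neq1$ be a character of the abelian group $\Lambda^2M^+$. Its kernel lies in a subgroup of some prime index $p$. Hence there is a non-zero alternating form $\omega$ on $M^+/pM^+$ such that $\omega(x,x')\ne0$ implies $\chi(E(x,x'))\ne1$. For uniformly random $x$ and $x'$, we have $\omega(x,x')\neq0$ with probability at least $3/8$. Suppose that $g$ is uniformly distributed modulo $p$ and that $j\ge4$. Then $\omega(ge_{3i-1},ge_{3i})\ne0$ with probability at least $3/8-2^{1-j}\ge1/4$, conditionally on the preceding pairs. So the expected value at $\chi$ of the product above is at most $\delta=(1-\kappa/4)^j$.

Let $A_n$ be the expectation of $A_g$, where $g$ is the $n$-th step of a finitely supported, lazy, symmetric, generating random walk on $\mathrm{SL}(M^+)$. This walk equidistributes modulo every prime. In any unitary representation, every weak limit point $A$ of $(A_n)$ therefore satisfies $A\le p_{\Lambda^2M^+}+\delta$. In the same way, $A\le p_{\Lambda^2M^-}+\delta$.

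Every root element of $\Omega$ lies in $\Lambda^2M^\pm$, or is a commutator of two such elements. Lemma 2.2 gives $d_A(\Omega)=O(d^2\sqrt\delta)$. By Lemma 3.1 with $F=0$, we get $A\le p_H+\varepsilon/2$ for large $j$.

Since $H$ has (T), the projection $p_H$ belongs to $C^*(H)$. We have shown that $\limsup_n\varphi(A_n-p_H)\le\varepsilon/2$ for every state $\varphi$. By the minimax theorem, some finite convex combination of the operators $A_g$ is at most $p_H+3\varepsilon/4$. It remains to approximate its weights by rational numbers. ∎

### 3.3. Putting the frames in general position

**Lemma 3.3.** *Let $\varepsilon>0$ and let $d$ be large. Let $F_0=\mathbf Z^b$, with $b$ arbitrary, and let $y\in\mathrm{Hom}(M,F_0)$ have independent entries, uniform in $\{-1,0,1\}$. Then*
$$\mathbf E\,p_{g_yHg_y^{-1}}\le p_{\mathscr P(F_0)}+\varepsilon .$$

*Proof.* Conditioning on $y(e_1)$ and $y(e_1^*)$ and conjugating, we may assume that both vanish. Let $A$ be the conditional average, and let $M_1=\{e_1,e_1^*\}^\perp\subset M$.

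The group $g_yHg_y^{-1}$ contains $E(e_1,m+y(m))$ for all $m\in M_1$. A non-trivial character of $M_1\oplus F_0$ is trivial on the graph of $y$ with probability at most $\delta=(2/3)^{2d-2}$. Hence $A\le p_Q+\delta$ for $Q=E(e_1,M_1\oplus F_0)$, and similarly with $e_1^*$ in place of $e_1$. Every root element of $\Omega$ lies in one of these two groups, or is a commutator of elements of them. Lemmas 2.2 and 3.1 give $A\le p_{\mathscr P(F_0)}+O(d^3\sqrt\delta)$. ∎

**Lemma 3.4.** *Let $\varepsilon>0$. There is $d$ such that, for all large $b$, the group $\mathscr P(\mathbf Z^b)$ has a $3\varepsilon$-expanding finite family of frames with the following properties. Each frame has the form $g_y(R)$, where $R$ is a frame from Lemma 3.2. For any two members $g_y(R)$ and $g_{y'}(R')$ with different indices, the map $y\oplus y'\colon M\oplus M\to\mathbf Z^b$ is split injective.*

*Proof.* Fix $d$ as in Lemmas 3.2 and 3.3. For each frame $R$ of Lemma 3.2, take $n=b^7$ independent samples $y_1,\dots,y_n$ of the random map of Lemma 3.3. As $b\to\infty$, with probability tending to $1$, all the matrices $y\oplus y'$ contain every unit row. They are then split injective.

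The expected value of the average of the projections is at most $p_{\mathscr P(\mathbf Z^b)}+2\varepsilon$. Let $P$ be the group of $R$. It remains to bound, in all unitary representations at once, the norm of
$$f=\frac1n\sum_{i=1}^n\big(p_{g_{y_i}Pg_{y_i}^{-1}}-\mathbf E\,p_{g_yPg_y^{-1}}\big).$$

Put $q=b^3$. The support of $f^q$ consists of matrices in $P\ltimes U(\mathbf Z^b)$ having $O(b^2)$ entries of size $O(q^2)$. So it has at most $S=e^{O(b^2\log b)}$ elements. Let $\tau$ be the canonical trace of the group algebra. In any unitary representation,
$$\|f\|^{2q}\le\|f^q\|_1^2\le S\,\tau(f^{2q}).$$
In the expansion of $\mathbf E\,\tau(f^{2q})$, a term vanishes if some index occurs exactly once. At most $n^qq^{2q}$ terms remain, each of modulus at most $n^{-2q}$. Thus $\mathbf E\,\tau(f^{2q})\le b^{-q}$. By Markov's inequality, $S\,\tau(f^{2q})\le\varepsilon^{2q}$ with probability tending to $1$. ∎

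### 3.4. Spreading the frames over many clusters

We now increase the rank of $F$, keeping the number of frames proportional to it. Reaching large abelian subgroups from few generators is in the spirit of Kassabov's work [K1].

**Proposition 3.5.** *There exist integers $D\le K$, a free abelian group $F=\bigoplus_{I\in\mathbf Z/K}F_I$, and subspaces $W_t^\infty\subset F_I\otimes\mathbf R$ indexed by $t=(I,a)\in\mathcal I=\mathbf Z/K\times\{1,\dots,D\}$, which pairwise intersect trivially and have the following property. There are families of frames $(R_t)_{t\in\mathcal I}$ in $L$, with spans $W_t$ arbitrarily close to $W_t^\infty$, such that:*

1. *the groups $P_t$ form a $\frac13$-expanding family in $\mathscr P(F)$;*
2. *for $s\ne t$, the union $R_s\cup R_t$ is a basis of a primitive sublattice of $L$.*

*Proof.* Put $\varepsilon=1/12$ and fix $d$ as in Lemma 3.4. Choose an integer $C$ so large that $\delta=16/C$ satisfies $2C_0d\sqrt\delta\le\varepsilon$. Fix $b>C$ and a family of $D_0$ frames as in Lemma 3.4. Put $D=CD_0$ and $F_I=\mathbf Z^{2b}$, so that $F$ has rank $n=2bK$.

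We shall construct maps $\iota_\beta\colon\mathbf Z^b\to F$, indexed by $\beta=(I,c)\in\mathbf Z/K\times\{1,\dots,C\}$, with the following properties.

- (a) Any $8K$ of their images span $F\otimes\mathbf Q$.
- (b) Any $16K$ of their images generate $F$.
- (c) If $\beta=(I,c)$ and $\beta'=(I',c')$ are distinct, then $\iota_\beta\oplus\iota_{\beta'}$ contains every unit row among the rows outside $F_I$ and $F_{I'}$.

Start with independent, uniformly random $\{0,1\}$-matrices. Property (c) holds with probability tending to $1$ as $K\to\infty$. Over any field, a random column avoids a given proper subspace with probability at least $1/2$. By Hoeffding's inequality, the $4n$ columns of $8K$ given matrices fail to span with probability at most $e^{-n/2}$.

Given $16K$ matrices, apply this over $\mathbf Q$ to the first half. We obtain a non-zero $n\times n$ minor, which has at most $n^2$ prime divisors. Apply it next to the second half, modulo each of these primes. Altogether, (a) or (b) fails with probability at most $2^{CK+1}(1+n^2)e^{-bK}$, which tends to $0$. Fix $K\ge D$ and matrices satisfying (a), (b) and (c).

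For $\beta=(I,c)$, define $\lambda_\beta\colon\mathbf Z^b\to F_I$ by $x\mapsto(x,cx)$. One index at a time, replace $\iota_\beta$ by $\iota_\beta+N_\beta\lambda_\beta$. This preserves (c). It preserves (a) for all but finitely many $N_\beta$. It preserves (b) if $N_\beta$ is divisible by the index of every subgroup generated by $16K-1$ of the other images; these indices are finite by (a). So all the $N_\beta$ can be taken arbitrarily large.

Let the $R_t$ be the images of the $D_0$ frames under the embeddings induced by the $\iota_\beta$. Assertion (2) follows from (c) and Lemma 3.4, by projecting to $F$. As $N_\beta\to\infty$, the span of the image of $g_y(R)$ tends to the span of $\lambda_\beta y(R)$. These limits pairwise intersect trivially.

Let $A$ be the average of the projections $p_{\mathscr P(\iota_\beta\mathbf Z^b)}$. Then $d_A(\Omega)=0$. By (b), a non-trivial character of $F$ is trivial on at most a proportion $\delta$ of the images, so $A\le p_{E(e_1,F)}+\delta$. Lemmas 2.2 and 3.1 give $A\le p_{\mathscr P(F)}+\varepsilon$. The average of the $p_{P_t}$ is at most $A+3\varepsilon$, which proves (1). ∎

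The purpose of condition (2) is the following. Orthogonal complements refer to the indefinite form on $V=L\otimes\mathbf R$.

**Lemma 3.6.** *Let $x\in\mathrm O(L)$. If $(x-1)W_s^\perp\subset W_t$, then $x\in P_tP_s$. If $(x-1)V\subset W_t$, then $x\in P_t$.*

*Proof.* Let $\pi$ be the orthogonal projection onto $W_t$. If $xz-z\in W_t$, then $\pi xz$ and $\pi z$ have the same length.

Suppose that $s=t$. Then $\pi xz=0$ for $z\in W_t^\perp$, so $x$ fixes $W_t^\perp$ pointwise. It thus permutes the roots of $R_t$ up to sign. As $R_t$ spans a primitive sublattice of the unimodular lattice $L$, we have $r/2\in\pi L$ for $r\in R_t$. Hence $(xr-r)/2\in L$, and so $xr=\pm r$. Therefore $x\in P_t$. This also proves the second assertion.

Suppose that $s\ne t$. Then $\pi$ maps $W_s^\perp$ onto $W_t$. Since $W_t$ is definite, there is a real isometry $k$, trivial on $W_t^\perp$, which agrees with $x$ on $W_s^\perp$. Write $x=kk'$, so that $k'$ is trivial on $W_s^\perp$. For $z\in L$, the vector $(x-1)z=(k-1)k'z+(k'-1)z$ lies in $L\cap(W_t\oplus W_s)$. By (2), both summands lie in $L$. So $k$ and $k'$ are integral, and the first case applies to them. ∎

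## 4. Configurations of subspaces and positive maps

A **configuration** is a finite family of pairs of non-zero subspaces $W_t\subset V$ and $W_t'\subset V'$, in finite-dimensional real vector spaces. We put
$$K_t=W_t\otimes W'_t,\qquad \mathcal K=\sum_tK_t.$$

We call the configuration **clustered** if there are decompositions $V=\bigoplus V_I$ and $V'=\bigoplus V'_J$ such that:

- $W_t\subset V_{I_t}$ and $W'_t\subset V'_{J_t}$;
- the **cells** $(I_t,J_t)$ are pairwise distinct;
- $W_s\cap W_t=0$ and $W_s'\cap W_t'=0$ for $s\ne t$.

The spaces $K_t$ then resemble the orthogonal product vectors studied in [BDM].

**Proposition 4.1.** *Every configuration sufficiently close to a clustered one has the following properties.*

1. *A non-zero tensor $x\otimes y$ lies in $\mathcal K$ only if it lies in some $K_t$.*
2. *There is a positive semidefinite symmetric bilinear form $\mathcal C$ on $V\otimes V'$, with kernel exactly $\mathcal K$, such that $\mathcal C(W_t\otimes V',\,V\otimes W'_t)=0$ for all $t$.*

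*If the subspaces are rational, then $\mathcal C$ can be taken rational.*

*Proof.* (1) Consider first a clustered configuration. Suppose that $x\otimes y\in\mathcal K$, and let $x_I$ and $y_J$ be non-zero components. Then $(I,J)$ is the cell of some $t$, with $x_I\in W_t$ and $y_J\in W'_t$. No non-zero vector lies in two of the $W_t$, or in two of the $W'_t$. So $I$ and $J$ are unique, as required.

Now let a sequence of configurations converge to the clustered one, and let $x\otimes y=\sum_sk_s$ be unit tensors in the corresponding spaces $\mathcal K$, with $k_s\in K_s$. Along a subsequence there is $t$ such that the images $\bar x\in V/W_t$ and $\bar y\in V'/W'_t$ tend to $0$. In the limit, $\bigoplus_{s\ne t}K_s$ injects into $V/W_t\otimes V'/W'_t$. Hence $\sum_{s\ne t}\|k_s\|=O(\|\bar x\|\|\bar y\|)$. Projecting to $V/W_t\otimes V'$ gives $\|\bar x\|=O(\|\bar x\|\|\bar y\|)$. So eventually $\bar x=0$, and $x\otimes y=k_t$.

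(2) Let $\mathcal Q=(V\otimes V')/\mathcal K$. Denote by $A_t$, $B_t$ and $D_{ts}$ (for $s\ne t$) the images in $\mathcal Q$ of $W_t\otimes V'$, of $V\otimes W'_t$ and of $W_t\otimes W'_s$. In the clustered configuration, the sum $\sum K_t$ is direct, the first two spaces meet $\mathcal K$ exactly in $K_t$, and the third meets it trivially. These statements persist nearby. Hence $\mathcal Q$, $A_t$, $B_t$ and $D_{ts}$ vary continuously.

We need an inner product on $\mathcal Q$ which annihilates the image of the multiplication map
$$\mu\colon\bigoplus_tA_t\otimes B_t\to\mathrm{Sym}^2\mathcal Q .$$
In the clustered configuration there is one. Indeed, choose inner products on $V$ and $V'$ making the clusters orthogonal, and identify $\mathcal Q$ with the orthogonal complement of $\mathcal K$. It therefore suffices to show that the rank of $\mu$ is locally constant.

Since $D_{ts}\subset A_t\cap B_s$, each unordered pair $\{s,t\}$ gives a subspace of $\ker\mu$ isomorphic to $D_{ts}\otimes D_{st}$. It is spanned by the differences of $a\otimes b\in A_t\otimes B_t$ and $b\otimes a\in A_s\otimes B_s$. We claim that in the clustered configuration, $\ker\mu$ is the direct sum of these subspaces.

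There, $\mathcal Q$ is graded by the pairs $(I,J)$, and $\mathrm{Sym}^2\mathcal Q$ by the unordered pairs $\{\alpha,\beta\}$ of those. Write $\alpha=(I,J')$ and $\beta=(I',J)$. Only an index $t$ with cell $(I,J)$ and an index $s$ with cell $(I',J')$ can contribute to this component.

If $\alpha=\beta$, only one index contributes, and there is no kernel because $A_t\cap B_t=0$. If $\alpha\ne\beta$, there is a kernel only when both $s$ and $t$ exist. It is then $(A_t\cap B_s)_\alpha\otimes(B_t\cap A_s)_\beta$. So we must check that $(A_t\cap B_s)_\alpha=D_{ts}$.

Suppose that $a=b+k$ in $V_I\otimes V'_{J'}$, with $a\in W_t\otimes V'$, $b\in V\otimes W'_s$ and $k\in\mathcal K$. If $k\ne0$, then $\alpha$ is the cell of some $u$, and $k\in K_u$. If $u\notin\{s,t\}$, projecting to $V/W_t\otimes V'/W'_s$ gives $k=0$. If $u\in\{s,t\}$, we absorb $k$ into $a$ or $b$. In all cases, the class of $a$ lies in $D_{ts}$. This proves the claim.

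The direct sum in the claim persists nearby, so the rank of $\mu$ cannot increase. By semicontinuity it cannot decrease. Finally, the conditions on $\mathcal C$ consist of linear equations and an open condition, which gives the last assertion. ∎

Given such a form $\mathcal C$, define linear maps $\Theta$ from $\mathrm{Sym}^2V$ to symmetric forms on $V'$, and $\Theta'$ from $\mathrm{Sym}^2V'$ to symmetric forms on $V$, by
$$\Theta(x^2)(y,y)=\Theta'(y^2)(x,x)=\mathcal C(x\otimes y,x\otimes y).$$
The **support** of a positive semidefinite tensor $Z=\sum x_i^2$ is the span of the $x_i$. Proposition 4.1 yields the following two properties, and likewise for $\Theta'$.

- **(Θ1)** If $Z\ge0$ is non-zero, then $\Theta(Z)\ge0$. Its kernel is $W'_t$ if $Z$ is supported in $W_t$, and is zero if $Z$ is supported in no $W_t$.
- **(Θ2)** If $u\in W_t$ and $x\in V$, then $W'_t$ lies in the kernel of $\Theta(u\cdot x)$.

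Indeed, $2\Theta(u\cdot x)(y,y')=\mathcal C(u\otimes y,x\otimes y')+\mathcal C(u\otimes y',x\otimes y)$, and both terms vanish for $y\in W'_t$.

## 5. Faithful representations by block matrices

### 5.1. The group $G$ and the representations $\rho_T$

Retain the notation of Proposition 3.5. Let $\mathscr P=\mathscr P(F)$ act on $V=L\otimes\mathbf R$, and let $\mathscr P'$ be a second copy, acting on $V'$. For $t=(I,a)$, let $P'_t$ and $W'_t$ be the copies of $P_{(I+a,a)}$ and $W_{(I+a,a)}$.

Since $D\le K$, the cells $(I,I+a)$ are pairwise distinct. The limit configuration is thus clustered, with $(M\oplus F^*)\otimes\mathbf R$ as an additional cluster. We fix frames so close to the limit that Proposition 4.1 applies, and we define $G$ as in Theorem 1.3. By Proposition 2.1, the group $G$ has (T). It retracts onto $\mathscr P$ and onto $\mathscr P'$.

We identify symmetric forms with symmetric tensors by means of the unimodular form of $L$. A form then has $W_t$ in its kernel if and only if it is a tensor in $\mathrm{Sym}^2(W_t^\perp)$. For $x\in\mathscr P$ and $Y=\sum\pm\zeta_i^2$, put
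$$x[Y]=\sum\pm\big((x-1)\zeta_i\big)^2 .$$

Let $\mathcal W=\mathrm{Sym}^2(V\oplus V)$. Define linear maps by
$$\sigma(x)(\xi,\eta)^2=(x\xi,\eta)^2,\qquad \iota(\zeta^2)=(\zeta,\zeta)^2,\qquad \pi\big((\xi,\eta)^2\big)=(\xi-\eta)^2 .$$
Then $\sigma$ is a faithful representation of $\mathscr P$, and $\pi(\sigma(x)-1)\iota Y=x[Y]$. We use the same letters for the corresponding maps on the primed side.

For $u=(w,w')\in\mathcal W\oplus\mathcal W'$, put $X(u)=\Theta\pi w$ and $X'(u)=\Theta'\pi w'$. For $x\in\mathscr P$ and $x'\in\mathscr P'$, set
$$\rho_T(x)u=\big(\sigma(x)w+T(\sigma(x)-1)\iota X'(u),\ w'\big),$$
$$\rho_T(x')u=\big(w,\ \sigma(x')w'+T(\sigma(x')-1)\iota X(u)\big).$$
The first formula is conjugate to $\sigma\oplus1$, so it defines a faithful representation of $\mathscr P$; similarly for the second. After scaling $\mathcal C$, all matrix entries lie in $\mathbf Z[T]$. We write $gu$ for $\rho_T(g)u$.

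If $k\in P_t$, then $\pi(\sigma(k)-1)\mathcal W\subset W_t\cdot V$. By (Θ2),
$$W'_t\ \text{ lies in the kernel of }\ X(ku)-X(u).\tag{5.1}$$
It follows that $\iota(X(ku)-X(u))$ is fixed by $\sigma(P'_t)$. The same holds with the two sides exchanged. The defining formulas now show that $\rho_T(P_t)$ commutes with $\rho_T(P'_t)$. Thus $\rho_T$ is a representation of $G$.

### 5.2. The effect of one syllable

Let $\ell$ be the word length on $G$ with respect to the union of the $P_t$ and the $P'_t$. Thanks to the retractions, its restriction to $\mathscr P$ is the word length of $\mathscr P$.

Fix Euclidean norms, and use operator norms for matrices and forms. For a form $S$ and a number $c$, the phrase "$S\ge c$ on $W$" means that $S(y,y)\ge c\|y\|^2$ for $y\in W$. Fix a complement $V'_t$ of each $W'_t$.

Let $\mathcal X$ and $\mathcal X'$ be the sets of forms of norm one of the type $\Theta(Z)$ and $\Theta'(Z)$ respectively, with $Z\ge0$. By (Θ1) these sets are compact, and the support of any element of $\mathcal X'$ is $V$ or some $W_s^\perp$.

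**Lemma 5.1.** *There are $c,\delta\in(0,1)$ with the following property. Let $Y\ge0$ have norm one and lie within distance $\delta$ of $\mathcal X'$. Let $1\ne x\in\mathscr P$, and put $S=\Theta(x[Y])$.*

1. *If $\ell(x)\ge2$, then $\|S\|\ge c\|x\|^2$. If $x\in P_s$ and $Y\ge c_1$ on $W_s$, then $\|S\|\ge cc_1\|x\|^2$.*
2. *We have $S\ge c\|S\|$ on $W'_t$, unless $x=kx_0$ with $k\in P_t$ and $\ell(x_0)=\ell(x)-1$.*
3. *Either $S\ge c\|S\|$ on $V'$, or we can write $x=kx_0$, with $k\in P_t$ and $\ell(x_0)=\ell(x)-1\le1$, in such a way that $S-\Theta(x_0[Y])\ge c\|S\|$ on $V'_t$.*

*The same holds with the two sides exchanged.*

*Proof.* If $x\in P_s$, then $x[Y]$ is supported in $W_s$. All three assertions follow from (Θ1) and compactness, with $x_0=1$.

For $\ell(x)\geq 2$, by compactness it suffices to establish strict inequalities for $Y\in\mathcal X'$, both for each fixed $x$ and for each limit of the matrices $(x-1)/\|x\|$ as $x\to\infty$.

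Let $x_\infty$ be such a limit. It is non-zero, and its image and $(\ker x_\infty)^\perp$ are totally isotropic. As the $W_s$ are definite, $x_\infty$ does not vanish on any $W_s^\perp$. It therefore maps the support of $Y$ onto a non-zero totally isotropic subspace, which lies in no $W_t$. By (Θ1), the corresponding limit of $S/\|x\|^2$ is positive definite.

Now fix $x$ with $\ell(x)\ge2$, and suppose that $S$ is not positive definite. Then $x-1$ maps the support of $Y$ into some $W_t$. By Lemma 3.6, that support is $W_s^\perp$ with $s\ne t$, and $x=kx_0$ with $k\in P_t$ and $x_0\in P_s$. Moreover $x[Y]\ne0$, since otherwise $x\in P_s$. Hence $S$ has kernel exactly $W'_t$, while $x_0[Y]=0$. All three assertions follow. ∎

### 5.3. Faithfulness

We say that $g\in G$ **ends with** a generator $k$ if $\ell(k^{-1}g)<\ell(g)$. We call $g$ **$\mathscr P$-terminal** if it ends with no generator from $\mathscr P'$, and we define $\mathscr P'$-terminal elements symmetrically. The identity is terminal on both sides.

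Fix $v=(w,w')$ such that $\pi w$ and $\pi w'$ are positive definite. Then $X(v)$ and $X'(v)$ are positive definite. Decreasing $c$, we may assume that $X(v)\ge c\|X(v)\|$ and $X'(v)\ge c\|X'(v)\|$.

**Proposition 5.2.** *There is $C_1$ such that, for all large $T$ and all $g\in G$, the following assertions and their mirror images hold for $X=X(gv)$.*

- **(A)** $X\ge0$.
- **(B)** *If $g$ is $\mathscr P$-terminal, then $\|gv\|\le C_1\|X\|$, and $X/\|X\|$ lies within distance $\delta$ of $\mathcal X$. Moreover, $X\ge\frac c2\|X\|$ on $W'_t$ for each $t$ such that $g$ ends with no element of $P_t$.*
- **(C)** *If $g\ne1$ is $\mathscr P$-terminal, then $\|X\|>\max\{\|X(v)\|,\|X'(v)\|\}$.*

*Proof.* We use induction on $\ell(g)$. The case $g=1$ holds if $C_1$ is large enough. Implied constants below do not depend on $g$, $T$ or $C_1$.

If $g$ ends with $k'\in\mathscr P'$, then $X(gv)=X(k'^{-1}gv)$, and (A) follows by induction. So assume that $g\ne1$ is $\mathscr P$-terminal. Write $g=xh$ with $x\in\mathscr P$ and $\ell(g)=\ell(x)+\ell(h)$, taking $\ell(h)$ minimal. Then $x\ne1$ and $h$ is $\mathscr P'$-terminal. Put
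$$n=\|X'(hv)\|,\qquad Y=X'(hv)/n,\qquad S=\Theta(x[Y]).$$
By induction, $Y$ satisfies the hypotheses of Lemma 5.1, and $\|hv\|\le C_1n$. The definition of $\rho_T$ gives
$$X(gv)=TnS+O(C_1n\|x\|^2),\qquad \|gv\|=O\big((T+C_1)\,n\|x\|^2\big).\tag{5.2}$$

Suppose that $x\in P_s$. Then $h$ ends with no element of $P'_s$: such an element commutes with $x$, so $g$ would end with it as well. Hence $Y\ge c/2$ on $W_s$, by (B) for $h$. So in all cases, Lemma 5.1(1) gives
$$\|S\|\ge\tfrac12c^2\|x\|^2 .$$

The error term in (5.2) is therefore $O(C_1/T)$ relative to $Tn\|S\|$. When $T$ is large compared with $C_1$, we obtain $\|gv\|=O(\|X\|)$. The implied constant does not depend on $C_1$, and we choose $C_1$ at the outset to exceed it.

Since $x[Y]\ge0$, we have $S/\|S\|\in\mathcal X$, which gives the second part of (B). The third part follows from Lemma 5.1(2). Assertion (C) holds because $\|X\|$ is at least a fixed multiple of $Tn$, while $n\ge\|X'(v)\|$ by induction.

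It remains to prove (A). In the first case of Lemma 5.1(3), it follows directly from (5.2). In the second case, we have $g=kx_0h$ with $k\in P_t$. Put
$$\Delta=X(gv)-X(x_0hv).$$
By (5.1), the space $W'_t$ lies in the kernel of $\Delta$. Computing $X(x_0hv)$ as in (5.2) yields
$$\Delta=Tn\big(S-\Theta(x_0[Y])\big)+O(C_1n),$$
because $x$ and $x_0$ range over a finite set. So $\Delta$ is positive definite on the complement $V'_t$ when $T$ is large, and hence $\Delta\ge0$. Finally $\ell(x_0h)<\ell(g)$, so that $X(x_0hv)\ge0$ by induction. Therefore $X(gv)\ge0$. ∎

*Proof of Theorem 1.3.* Assertion (1) was proved in §5.1.

For (2), write $g\ne1$ as $xh$, where $x\in\mathscr P$ and $h$ is $\mathscr P'$-terminal. If $h=1$, then $\rho_T(g)\ne1$, since $\rho_T$ is faithful on $\mathscr P$. If $h\neq 1$, then $X'(gv)=X'(hv)\ne X'(v)$ by (C).

For (3), take $x\in\mathscr P$ and $x'\in\mathscr P'$ of length at least $2$, and put $\gamma=xx'$. As $T\to\infty$, the matrix $T^{-2}\rho_T(\gamma)$ converges. The limit has the same non-zero eigenvalues as the map $Y\mapsto\Theta'\big(x'[\Theta(x[Y])]\big)$. By Lemma 3.6 and (Θ1), this map sends positive definite forms to positive definite forms, so it is not nilpotent. ∎

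## 6. Thin quotients

*Proof of Theorem 1.2.* Let $T$ range over the large integers. Let $\bar\rho_T$ be the semisimplification of $\rho_T$ over $\mathbf Q$; it preserves a lattice. The Zariski closure of its image is reductive. Its identity component is semisimple, because finite index subgroups of $G$ have finite abelianization.

*Step 1: the kernel $N_T$ of $\bar\rho_T$ does not depend on $T$.* The group $N_T$ acts unipotently under the faithful representation $\rho_T$, so it is a nilpotent normal subgroup of $G$. Hence its image under any $\bar\rho_{T'}$ is finite. For $u\in N_T$, the coefficients of the characteristic polynomial of $\rho_{T'}(u)$ are therefore bounded polynomials in $T'$, and so they are constant. Thus $N_T$ acts unipotently under $\rho_{T'}$. Being normal, it lies in $N_{T'}$.

Fix $T$, put $\Gamma=\bar\rho_T(G)$, and let $\mathbf G$ be the Zariski closure of $\Gamma$. By Step 1, every $\bar\rho_{T'}$ is a representation of $\Gamma$. Let $\mathbf S_1,\dots,\mathbf S_m$ be the $\mathbf Q$-simple factors of the adjoint group of $\mathbf G^\circ$.

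*Step 2: each $\mathbf S_i$ has $\mathbf Q$-rank at least $2$.* The normal closure of $\Omega$ in $\mathscr P$ is $\Omega\ltimes U(F)$, which has index $2$ and contains no $P_t$. So the quotient of $G$ by the normal closure of the two copies of $\Omega$ is generated by two commuting involutions. The restriction of $\bar\rho_T$ to each copy of $\Omega$ extends to a representation of the split group $\mathrm{SO}(M)$, defined over $\mathbf Q$. It follows that $\mathbf G^\circ$ is generated by the $\Gamma$-conjugates of the two images of $\mathrm{SO}(M)$. Hence each $\mathbf S_i$ receives a non-trivial $\mathbf Q$-homomorphism from $\mathrm{SO}(M)$.

*Step 3: conclusion.* Let $\Gamma_0\le\Gamma\cap\mathbf G^\circ$ be a torsion-free subgroup of finite index in $\Gamma$. It embeds in $\prod_i\mathbf S_i(\mathbf Q)$. Its projection $\Gamma_i$ to $\mathbf S_i$ is Zariski dense, has (T), and lies in an arithmetic subgroup.

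Suppose that every $\Gamma_i$ has finite index in that arithmetic subgroup. By Step 2, each $\Gamma_i$ is then an irreducible lattice of higher rank. By Margulis' normal subgroup theorem [Ma], the group $\Gamma_0\cap\mathbf S_1$ is trivial or has finite index in $\Gamma_1$. By induction on $m$, the group $\Gamma$ is thus abstractly commensurable with a product of some of the $\Gamma_i$.

By Margulis' superrigidity theorem [Ma], such a group has only finitely many semisimple complex representations of each dimension, up to isomorphism. This contradicts Theorem 1.3(3), since the spectral radius of $\bar\rho_{T'}(\gamma)$ is unbounded.

Hence some $\Gamma_i$ has infinite index in an arithmetic subgroup of $\mathbf S=\mathbf S_i$. Its intersection with $\mathbf S(\mathbf Z)$ has finite index in $\Gamma_i$, and it is the required group. ∎
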